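\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}

\theoremstyle{plain}
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{proposition}[definition]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[definition]{Remark}

\newcommand{\dist}{\operatorname{dist}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\pk}{\operatorname{pk}}
\newcommand{\Ex}{\mathbf{E}}
\newcommand{\cx}{\mathfrak{c}}

\title[A Quasi-Polynomial Margulis Lemma]{A Quasi-Polynomial Margulis Lemma in Variable Negative Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that $\exp(-C\log^5 n)$, with $C$ an absolute constant, is a Margulis number for every closed $n$-manifold with sectional curvature in $[-1,0)$. The classical bounds are exponentially small in $n$. No pinching is assumed, and negative curvature enters only through the malnormality of maximal abelian subgroups.
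\end{abstract}

\maketitle

\section*{Introduction}

\subsection*{The Margulis Constant}

Let $M$ be a closed Riemannian $n$-manifold with $-1\le\sec<0$. A number $\mu>0$ is a \textit{Margulis number} for $M$ if, at every point, the loops of length less than $\mu$ generate a cyclic subgroup of $\pi_1(M)$. The Margulis lemma provides such a number depending only on $n$ \cite{Gromov1978,BGS}. It underlies the thick-thin decomposition, and through it many of the known relations between volume and topology in negative curvature.

The usual proofs look for an element whose rotational part is close to the identity, and find it by the pigeonhole principle. This gives a constant of size $\exp(-Cn^2)$ for general discrete groups \cite[p.~107]{BGS}. For closed negatively curved manifolds, Buser and Karcher obtained $\exp(-Cn)$ \cite[\S 2.5]{BK}, and Kellerhals gave an explicit bound for hyperbolic manifolds \cite{Kellerhals}. In the other direction, Kapovich constructed free groups acting on hyperbolic $n$-space with Margulis numbers at most $C/\sqrt n$; see \cite[Section~5]{Belolipetsky}. In that survey Belolipetsky notes that the known lower bounds all decay exponentially, poses the problem of finding a better one, and suggests that a polynomial bound should hold for hyperbolic space. Is the exponential loss real, at least when the curvature is allowed to vary?

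We show that it is not. By Theorem~\ref{thm:main} and Corollary~\ref{cor:closed},
\begin{equation*}
\mu=\exp(-C\log^5 n)
\end{equation*}
is a Margulis number for every $M$ as above.

\subsection*{The Method}

At this scale there are too few short elements for the pigeonhole principle in $O(n)$, so we count conjugates instead. A \textit{sheet} is a small piece of an affine subspace that is preserved to second order by the short elements. Its \textit{complexity} is the logarithm of a packing number of its image in $M$. In Section~\ref{sec:sheets} we show that two very short non-commuting loops produce a sheet carrying a very dense orbit. In Section~\ref{sec:trace} we relate packing numbers to a trace of Gaussian kernels. The contradiction is then reached in two steps:
\begin{itemize}
\item Step 1 (Theorem~\ref{thm:step1}): the complexity of a dense sheet is large, and it controls the packing numbers of that sheet at much smaller scales.
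\item Step 2 (Theorem~\ref{thm:step2}): the complexities of sheets at successive scales add up. Hence near any dense sheet there is another sheet of at most half the complexity.
\end{itemize}

\subsection*{Final Remark}

We do not reach a polynomial bound, and we do not treat torsion or non-abelian cusp groups. Several ingredients are classical. The commutator arguments are those of Zassenhaus \cite{Zassenhaus}, in the Riemannian form of \cite{Gromov1978,BK}. Choosing a scale of slow growth goes back to Gromov \cite{Gromov1981}. Counting the conjugates of an abelian subgroup is Jordan's idea \cite{Jordan}, and we carry it out by the unfolding used in Selberg's trace formula \cite{Selberg}. Averaging $\log|1-e^{i\phi}|$ against a positive definite weight is a device of Blanksby and Montgomery \cite{BM}. Our sheets are tangent to height ridges in the sense of \cite{Eberly}.

\section{Short elements and sheets}\label{sec:sheets}

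This section states the theorem and constructs a dense sheet from a counterexample. We begin with the class of groups.

\begin{definition}
A group $\Gamma$ is \textbf{CSA} if the centralizer $A$ of each non-trivial element is abelian and satisfies $A\cap hAh^{-1}=\{1\}$ for all $h\notin A$.
\end{definition}

In a CSA group, commutation is transitive on non-trivial elements, and
\begin{equation}\label{eq:csa}
\text{if $g\ne1$ commutes with $hgh^{-1}$, then $g$ commutes with $h$.}
\end{equation}
For a discrete group of isometries, put $\Gamma_r(x)=\{\gamma: d(x,\gamma x)\le r\}$ and $N(x,r)=|\Gamma_r(x)|$. Let $\mu(x)\in(0,\infty]$ be the least $r$ for which $\Gamma_r(x)$ contains two non-commuting elements.

\begin{theorem}\label{thm:main}
There is an absolute constant $C_*$ with the following property. Let $X$ be a complete Riemannian manifold of dimension $n\ge2$ with $|\sec|\le1$ and injectivity radius at least $1$. Let $\Gamma$ be a discrete, torsion-free CSA group of isometries of $X$. Then
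\[
\mu(x)\ge\exp(-C_*\log^5n)\qquad\text{for all }x\in X.
\]
\end{theorem}

\begin{corollary}\label{cor:closed}
The number $\exp(-C_*\log^5n)$ is a Margulis number for every closed $n$-manifold with $-1\le\sec<0$.
\end{corollary}

\begin{proof}
Every non-trivial deck transformation of the universal cover has a unique axis, and the stabilizer of an axis is infinite cyclic. So the deck group is torsion-free and CSA, and its abelian subgroups are cyclic.
\end{proof}

\begin{remark}
The same proof covers complete manifolds with $-1\le\sec<0$ and no parabolic elements. Since free groups are CSA, Kapovich's examples show that the bound in Theorem~\ref{thm:main} cannot exceed $C/\sqrt n$.
\end{remark}

\subsection{The Setting}

The letters $C,c$ denote positive absolute constants. By Lemma~\ref{lem:zass}, $\mu_0=\inf\mu\ge e^{-Cn^2}$, so we may assume that $n$ is large. Put
\[
L=\log n,\quad \varepsilon=n^{-20},\quad P=e^{10^5L^2},\quad \theta=n^{-4C_1-100},\quad Q=n^4/\theta,\quad \eta=\frac1{C_3L^3}.
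\]
Here $C_1$ comes from Lemma~\ref{lem:ridge}, the large constant $C_3$ is fixed at the end of the proof, and $C_*$ is chosen last.

Suppose that $\mu_0<\exp(-C_*L^5)$, and take $x_0$ with $\mu(x_0)\le2\mu_0$. Consider the radii $r=2\mu_0e^{1/\eta}Q^j$ for $0\le j\le 4L/\eta$. Counting the powers of one element, and using Lemma~\ref{lem:zass}, we get $1/\eta\le\log N(x_0,r)\le Cn^2$. So one of these radii satisfies $\log N(x_0,Qr)\le(1+\eta)\log N(x_0,r)$. Rescale the metric to make this radius equal to $1$. With $\Lambda=\exp(CL^2/\eta)$, we now have
\begin{equation}\label{eq:setting}
G:=\log N(x_0,1)\ge1/\eta,\qquad N(x_0,Q)\le e^{(1+\eta)G},\qquad \mu\ge\Lambda^{-1}\text{ everywhere}.
\end{equation}
Let $A$ be a maximal abelian subgroup, and take $b\in\Gamma_1(x_0)\setminus A$. The products $aba'$ with $a,a'\in A$ are distinct, so
\begin{equation}\label{eq:abelian}
|A\cap\Gamma_{Q/3}(x_0)|\le N(x_0,Q)^{1/2}\le e^{0.6G}.
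\end{equation}

Use normal coordinates $V=T_{x_0}X$. All base points below lie within $Q/10$ of $x_0$, and sums over group elements run over $S=\Gamma_Q(x_0)$. We write $\gamma v=t(\gamma)+\rho(\gamma)v$ for the affine isometry approximating $\gamma\in S$ (see the appendix). Two kinds of errors will be omitted from the formulas.
\begin{itemize}
\item We pass freely between the true and the affine action, between $\gamma(\gamma'v)$ and $(\gamma\gamma')v$, and between the Riemannian and the Euclidean metric. By \eqref{eq:BK} the errors are at most $\Lambda^{-100}$ once $C_*$ is large. All scales at which we work exceed $\Lambda^{-1}$.
\item We have $|S|\le e^{Cn^2}$. So in a sum over $S$ of Gaussians of width $s$, the terms whose argument exceeds $n^2s$ add up to less than $e^{-n^4/3}$.
\end{itemize}

\subsection{Sheets}

For a subspace $E\subset V$, let $\Pi_E$ denote the orthogonal projection onto $E$.

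\begin{definition}
A \textbf{sheet} is a triple $(y,E,R)$, consisting of a point, a linear subspace and a radius, such that every $\gamma$ with $d=|\gamma y-y|\le R$ satisfies
\[
\dist(\gamma y-y,E)\le d^2/R,\qquad \|[\rho(\gamma),\Pi_E]\|\le d/R.
\]
It is \textbf{dense} if $\dim E\le m_0:=4\eta G$ and $N(y,R/30)\ge e^{0.8G}$.
\end{definition}

We will use the following form of the pigeonhole principle. Let $r'\le r$ and $T\subset\Gamma_r(y)$, and suppose that the vectors $\gamma y-y$, $\gamma\in T$, lie within $r'/10$ of an $m$-dimensional subspace. Covering the $r$-ball of that subspace by balls of radius $r'/4$ gives
\begin{equation}\label{eq:cover}
N(y,r')\ge|T|\,(r'/12r)^m.
\end{equation}

\begin{lemma}\label{lem:density}
Let $(y,E,R)$ be a sheet of dimension $m$. Suppose that $r'\le r_0\le R/100$, $|y'-y|\le r_0$ and $\dist(y',y+E)+r_0^2/R\le r'/100$. Then
\[
N(y',r')\ge(r'/R)^{6m}N(y,R/30).
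\]
In particular, $N(y',r')\ge e^{0.7G}$ if the sheet is dense and $r'\ge Re^{-L^3}$.
\end{lemma}

\begin{proof}
By \eqref{eq:cover}, $N(y,r/2)\ge2^{-5m}N(y,r)$ for $r\le R/30$. Hence $N(y,r_0)\ge(r_0/R)^{5m}N(y,R/30)$. Now apply \eqref{eq:cover} at $y'$ to $T=\Gamma_{r_0}(y)\subset\Gamma_{3r_0}(y')$. For the last claim, $6m_0L^3=24G/C_3\le0.1G$.
\end{proof}

Sheets come from critical points of the function
\[
\Theta_\sigma(v)=\sum_\gamma e^{-|\gamma v-v|^2/2\sigma^2}.
\]
Given $b$ and $\sigma$, choose $\gamma$ at random with probability proportional to its term in $\Theta_\sigma(b)$. This law is invariant under inversion. Put $t_\gamma=(\gamma b-b)/\sigma$, and let $\kappa$ be the covariance matrix of $t_\gamma$. We call $b$ \textbf{balanced} at scale $\sigma$ if $|\Ex\, t_\gamma|\le\theta$.

Since $(\rho(\gamma)-1)^Tt_\gamma=-t_{\gamma^{-1}}-t_\gamma$, we have $\nabla\log\Theta_\sigma(b)=2\Ex\,t_\gamma/\sigma$. Maximizing $\log\Theta_\sigma(v)-\theta|v-z|/\sigma$ over an affine subspace $z+E$ therefore gives a point $b\in z+E$ with
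\begin{equation}\label{eq:balance}
|b-z|\le n^3\sigma/\theta,\qquad \Theta_\sigma(b)\ge\Theta_\sigma(z),\qquad|\Pi_E\Ex\,t_\gamma|\le\theta/2.
\end{equation}

At a balanced point, one-sided bounds become two-sided. If $\langle\xi,t_\gamma\rangle\le\beta$ whenever $|t_\gamma|\le n^2$, then $\Ex|\langle\xi,t_\gamma\rangle|\le2\beta+\theta|\xi|$, and hence
\begin{equation}\label{eq:horizontal}
\langle\kappa\xi,\xi\rangle\le n^2|\xi|\,(2\beta+\theta|\xi|).
\end{equation}
If $b$ is a nearest point of its orbit to $b+\sigma\xi$, this holds with $\beta=n^4/2$.

\begin{lemma}\label{lem:ridge}
Let $C_1$ be a sufficiently large absolute constant, and let $b$ be balanced at scale $\sigma$. Then there is a sheet $(y,E,n^{-C_1}\sigma)$ with
\[
|y-b|\le8\theta\sigma,\qquad\|\Pi_E-\Pi_0\|\le n^{C_1}\theta,
\]
where $\Pi_0$ is a spectral projection of $\kappa$ on whose range $\kappa\ge1/2$. Suppose moreover that the orbit points within $n^3\sigma$ of $b$ lie within $e_0$ of an affine subspace $z+E'$. Then $\dist(y,z+E')\le3e_0$ and $\|(1-\Pi_{E'})\Pi_0\|\le2e_0/\sigma$.
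\end{lemma}

\begin{proof}
Normalize $b=0$ and $\sigma=1$. For $|v|\le1$, give the points $t_\gamma$ probabilities proportional to $e^{-|t_\gamma-v|^2/2}$. Let $v+F(v)$ be their mean and $\kappa(v)$ their covariance. Then $DF=\kappa(v)-1$ and $|F(0)|\le\theta$. The higher derivatives of $F$ are cumulants, so those of order at most three are bounded by $n^C$.

Choose a number in $[1/2,3/4]$ at distance at least $1/(10n)$ from the spectrum of $\kappa$. Let $\Pi(v)$ be the spectral projection of $\kappa(v)$ above this number, and put $\Pi_0=\Pi(0)$. For $|v|\le n^{-8}$, both $\Pi(v)$ and
\[
\Phi(v)=(1-\Pi(v))F(v)
\]
are smooth, with first and second derivatives bounded by $n^C$. Since $\gamma$ permutes the orbit, $\Phi(\gamma v)=\rho(\gamma)\Phi(v)$, and likewise for the derivative.

For $|v|\le8\theta$ we have $D\Phi(v)=(1-\Pi_0)(\kappa-1)+O(n^C\theta)$, and $1-\kappa\ge1/4$ on $\ker\Pi_0$. The contraction principle gives $y\in\ker\Pi_0$ with $|y|\le8\theta$ and $(1-\Pi_0)\Phi(y)=0$. As $1-\Pi_0$ is injective on $\ker\Pi(y)$, it follows that $\Phi(y)=0$.

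Differentiating $\Phi=(1-\Pi)\Phi$ shows that $B=D\Phi(y)$ takes values in $\ker\Pi(y)$. So $B$ has the same rank as $1-\Pi_0$, its non-zero singular values are at least $1/5$, and $E=\ker B$ satisfies $\|\Pi_E-\Pi_0\|\le n^C\theta$. If $d=|\gamma y-y|\le n^{-9}$, equivariance gives $\Phi(\gamma y)=0$ and $D\Phi(\gamma y)\rho(\gamma)=\rho(\gamma)B$. By Taylor's formula,
\[
|B(\gamma y-y)|\le n^Cd^2,\qquad\|[B,\rho(\gamma)]\|\le n^Cd.
\]
These estimates, for $\gamma$ and $\gamma^{-1}$, give the sheet inequalities.

Under the last hypothesis, the mean $y+F(y)$ lies within $e_0$ of $z+E'$. Also $\kappa(v)\le e_0^2$ as a quadratic form on $E'^\perp$, so $\|(1-\Pi_{E'})\Pi(v)\|\le2e_0$. It remains to note that $F(y)=\Pi(y)F(y)$ has length at most $1$.
\end{proof}

\begin{proposition}\label{prop:first}
There is a sheet $(y,E,R)$ with $R=n^{-C_1}$, $\dim E\le m_0$ and $N(y,R/30)\ge e^{0.9G}$.
\end{proposition}

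\begin{proof}
Apply \eqref{eq:balance} on all of $V$, with $z=x_0$ and $\sigma=1$. We get a balanced point $b$ with $\Theta:=\Theta_1(b)\ge e^G/2$, which we take as the origin. Let $W$ be the sum of the eigenspaces of $\kappa$ with eigenvalues at least $n^{-4C_1}$. We first show that $w=\dim W$ is at most $m_0$.

Let $T=1/\theta$, and let $D$ be the intersection of the ball $B_T$ with the Dirichlet domain of $b$ in $X$. For $\xi\in D$ we have $\Ex|\langle\xi,t_\gamma\rangle|\le2n^4$. Each element has probability at most $1/\Theta$. So at least $\Theta/3$ elements $\gamma$ satisfy
\[
|t_\gamma|\le n^2,\qquad|\langle\xi,t_{\gamma^{-1}}\rangle|\le4n^4.
\]
For these, $\langle\gamma\xi,t_\gamma\rangle=|t_\gamma|^2-\langle\xi,t_{\gamma^{-1}}\rangle\le5n^4$. Since $t_\gamma$ is an orbit point nearest to $\gamma\xi$, we get $\langle\gamma\xi,t_h\rangle\le6n^4$ whenever $|t_h|\le n^2$. By \eqref{eq:horizontal}, $\gamma\xi$ lies in
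\[
Z=\{v:|v|\le T+n^2,\ |\Pi_Wv|\le T/n^2\}.
\]
The volume of $Z$ is at most $2(C\sqrt n/n^2)^w\vol B_T\le2e^{-w}\vol B_T$. The translates of $D$ are essentially disjoint, and $N(x_0,Q)$ of them cover $B_T$. Thus
\[
\tfrac13\Theta\vol D\le\vol Z\le2e^{-w}N(x_0,Q)\vol D.
\]
By \eqref{eq:setting}, $w\le\eta G+3\le m_0$.

Now take the sheet of Lemma~\ref{lem:ridge}; its dimension is at most $w$. By Markov's inequality, at least $\Theta/2$ elements have $|t_\gamma|\le n^2$ and $\dist(t_\gamma,W)\le R/1000$. Then \eqref{eq:cover} gives $N(y,R/30)\ge N(b,R/100)\ge\frac14e^Gn^{-Cm_0}\ge e^{0.9G}$.
\end{proof}

\section{The trace of a plate}\label{sec:trace}

Far below its radius, a sheet behaves like an invariant affine subspace. In this section we measure its image in $\Gamma\backslash X$, first by packing numbers and then by a trace. Write $\bar d(v,w)=\min_\gamma|\gamma v-w|$. A set is \textbf{$\varrho$-separated} if distinct points of it have $\bar d>\varrho$.

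\begin{definition}
A \textbf{plate} is a triple $(y,E,r)$ such that $\dist(\gamma v,y+E)\le n^{-1000}r$ whenever $v\in y+E$, $|v-y|\le n^5r$ and $|\gamma y-y|\le n^5r$. The \textbf{packing number} $\pk(y,E,r;\alpha)$ is the largest size of an $\alpha r$-separated subset of the $r$-ball about $y$ in $y+E$.
\end{definition}

If $(y,E,R)$ is a sheet and $y'\in y+E$, then $(y',E,r)$ is a plate provided that, for some $r_0$,
\begin{equation}\label{eq:plate}
|y'-y|\le r_0,\qquad n^{1020}r_0^2/R\le r\le r_0.
\end{equation}
For the rest of this section we fix a plate, with $y=0$ and $m=\dim E$, and abbreviate $\pk(\alpha)=\pk(y,E,r;\alpha)$. The first lemma is a flat case of Toponogov's theorem.

\begin{lemma}\label{lem:contract}
Let $\mathcal P\subset E$ be $\varrho$-separated and lie within $r_1$ of $y'\in E$, where $r_1,|y'|\le2n^3r$ and $\varrho\ge n^{-500}r$. For $0<\lambda\le1$, there is a $\lambda\varrho/2$-separated subset of $E$ of the same size within $\lambda r_1$ of $y'$. Consequently
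\begin{equation}\label{eq:square}
\pk(\alpha)^2\le\pk(\alpha^3)\qquad\text{for }n^{-100}\le\alpha\le1/80.
\end{equation}
\end{lemma}

\begin{proof}
For $p\in\mathcal P$, let $y'+\xi_p$ be a translate of $p$ nearest to $y'$. Given $\gamma$ and $p\ne q$, put $t=\gamma y'-y'$ and $w=\rho(\gamma)\xi_p-\xi_q$. The inequalities $|t+\rho(\gamma)\xi_p|\ge|\xi_p|$ and $|\xi_q-t|\ge|\xi_q|$ give $\langle t,w\rangle\ge-|t|^2$. Therefore
\[
|t+\lambda w|^2-\lambda^2|t+w|^2\ge(1-\lambda)^2|t|^2\ge0.
\]
So the points $y'+\lambda\xi_p$ are $\lambda\varrho$-separated. Projecting them to $E$ moves them by at most $\lambda n^{-1000}r$.

For \eqref{eq:square}, contract a largest $\alpha r$-separated set by $1/2$ towards $0$. Then place a copy of the original set, contracted by $\alpha/40$, at each of the resulting points.
\end{proof}

In place of a fundamental domain we use the weight
\[
\omega(v)=\frac{e^{-|v|/r}}{1+\sum_\gamma e^{-|\gamma v|/r}},\qquad\Omega(v)=\sum_\gamma\omega(\gamma v).
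\]
The function $\log\omega$ is $2/r$-Lipschitz. We have $\Omega\le1$, and $\Omega(v)\ge1/10$ if $\bar d(v,0)\le2r$. For $n^{-200}r\le s\le n^{-3}r$, define the \textbf{trace}
\[
\tau(s)=(2\pi s^2)^{-m/2}\int_E\Theta_s(v)\,\omega(v)\,dv.
\]

In the normalized integrals below, the region $|v|>n^3r$ and the Gaussian tails contribute less than $e^{-n^3/4}$, and we discard them. On what remains, $v\mapsto\Pi_E(hv)$ has Jacobian $1+o(1)$ and differs from $hv$ by at most $n^{-1000}r$. Such a shift changes $\omega$ and each Gaussian by a factor $1+o(1)$. For the Gaussian integrands $f$ used below, we thus have the \textbf{unfolding} formula
\begin{equation}\label{eq:unfold}
\sum_h\int_Ef(hv)\,\omega(v)\,dv=(1+o(1))\int_Ef(v)\,\Omega(v)\,dv.
\end{equation}

\begin{proposition}\label{prop:trace}
The trace has the following properties.
\begin{enumerate}
\item[(a)] $\tau(s)\le C\pk(s/n^7r)$.
\item[(b)] If $s\le n^{-7}r$, then $\tau(s)\ge c\pk(n^7s/r)$.
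\item[(c)] If $A$ is a maximal abelian subgroup, then
\[
\tau(s)\ge\frac{c}{|A\cap\Gamma_{6r}(0)|}\sum_{a\in A\setminus\{1\}}(2\pi s^2)^{-m/2}\int_{v\in E,\,|v|\le r}e^{-|av-v|^2/2s^2}\,dv.
\]
\item[(d)] Let $s_1\le s_2\le n^{-14}r$, and suppose that $\Theta_{s_1}\ge4$ on the $n^3r$-ball of $E$. Then there is $\gamma\ne1$ in $\Gamma_{3n^3r}(0)$ such that
\[
\tau(s_1)\le C(s_2/s_1)^f\tau(s_2),
\]
where $f$ is the number of singular values of $(\rho(\gamma)-1)|_E$ below $n^{-10}$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Take a maximal $s/n^3$-separated set $\{y_i\}$ in the $n^3r$-ball of $E$. By Lemma~\ref{lem:contract}, it has at most $\pk(s/n^7r)$ points. Every $v$ in this ball has a translate within $s/n^3$ of some $y_i$, so
\[
\Theta_s(v)\le2\sum_i\sum_he^{-|hv-y_i|^2/2s^2}.
\]
Integrate, unfold, and use $\Omega\le1$.

(b) Let $p$ belong to an $n^7s$-separated set in the $r$-ball. For $1\le k\le n^3+1$, put
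\[
U_k=\{v\in E:\bar d(v,p)\le kn^3s\},\qquad|U_k|=\int_{U_k}\omega.
\]
The sets for different $p$ are disjoint. Since $e^{-Cn^2}\le s^{-m}|U_k|\le e^{Cn^2}$, some $k\le n^3$ has $|U_{k+1}|\le2|U_k|$.

Fix $v\in U_k$, and let $q(w)=\sum_he^{-|hw-v|^2/s^2}$. This function is invariant and, up to the discarded tails, supported in $U_{k+1}$. Unfolding gives
\[
\int q\,\omega\ge c(\pi s^2)^{m/2},\qquad\int q^2\omega\le C\int_Ee^{-|w-v|^2/s^2}q(w)\,dw\le C(\pi s^2/2)^{m/2}\Theta_s(v).
\]
By Cauchy--Schwarz, $\Theta_s(v)\ge c(2\pi s^2)^{m/2}/|U_{k+1}|$. So $U_k$ contributes at least $c$ to $\tau(s)$.

(c) By the CSA property, the elements $h^{-1}ah$ are distinct for distinct pairs $(Ah,a)$ with $a\in A\setminus\{1\}$. Each coset $Ah$ contains at most $|A\cap\Gamma_{6r}(0)|$ elements that map $v$ into the $3r$-ball. Hence
\[
|A\cap\Gamma_{6r}(0)|\,\Theta_s(v)\ge\sum_{h:\,|hv|\le3r}\ \sum_{a\in A\setminus\{1\}}e^{-|ahv-hv|^2/2s^2}.
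\]
Integrate against $\omega$, unfold, and keep only the $r$-ball, where $\Omega\ge1/10$.

(d) The identity contributes at most a quarter of $\tau(s_1)$. For $\gamma\ne1$ we need only integrate over the points with $|v|\le n^3r$ and $|\gamma v-v|\le n^2s_1$. If there are any, then $\gamma\in\Gamma_{3n^3r}(0)$. In suitable orthonormal coordinates on $E$,
\[
|\gamma v-v|^2=\ell^2+\sum_iq_i^2(v_i-c_i)^2,
\]
where the $q_i$ are the singular values. Multiply $v_i-c_i$ by $s_2/s_1$ for the $m-f$ indices with $q_i\ge n^{-10}$. This map has Jacobian $(s_2/s_1)^{m-f}$. It moves our points by at most $n^{12}s_2\le r$, so it changes $\omega$ by a factor at most $e^2$. The Gaussian of width $s_2$ at the image is at least the Gaussian of width $s_1$ at the original point. So the term of $\gamma$ in $\tau(s_1)$ is at most $e^2(s_2/s_1)^f$ times its term in $\tau(s_2)$. Sum over $\gamma$ and take the largest $f$.
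\end{proof}

\section{The complexity of a dense sheet}\label{sec:complexity}

We can now carry out the two steps of the introduction.

\begin{definition}
The \textbf{complexity} of a sheet $\Sigma=(y,E,R)$ is $\cx(\Sigma)=\log\pk(y,E,R/P;\varepsilon)$.
\end{definition}

A volume comparison gives $\cx(\Sigma)\le CnL$. For a given sheet, write $u(\gamma)=\Pi_E\rho(\gamma)|_E$. We will need the fact that a dense sheet has no short near-translations.

\begin{lemma}\label{lem:notranslation}
Let $(y,E,R)$ be a dense sheet. Then $\|u(a)-1\|>1/200$ for every $a\ne1$ in $\Gamma_{R/4n}(y)$.
\end{lemma}

\begin{proof}
On $\Gamma_{10R/n}(y)$, the map $u$ is orthogonal and multiplicative up to $O(1/n)$. Let $Z$ be the set of $\gamma\in\Gamma_{R/n}(y)$ with $\|u(\gamma)-1\|\le1/100$. We claim that the elements of $Z$ commute.

If not, put $t_\gamma=\gamma y-y$ and choose a non-commuting pair $\alpha,\beta\in Z$ minimizing $D=\max(|t_\alpha|,|t_\beta|)$. By \eqref{eq:setting}, $D\ge\Lambda^{-1}$. The vectors $t_\alpha,t_\beta$ lie within $D/n$ of $E$, so $\rho(\gamma)-1$ maps them to vectors of length at most $D/40$ for each $\gamma\in Z$. The commutator $g=\alpha^{-1}\beta^{-1}\alpha\beta$ satisfies $\|u(g)-1\|\le10^{-3}$ and
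\[
|t_g|=|(\rho(\alpha)-1)t_\beta-(\rho(\beta)-1)t_\alpha|\le D/20.
\]
For $g'=\alpha g\alpha^{-1}$ we have $\|u(g')-1\|\le1/100$ and $t_{g'}=\rho(\alpha)t_g+(1-\rho(g'))t_\alpha$, so $|t_{g'}|\le D/10$. By minimality, $g$ and $g'$ commute. By \eqref{eq:csa}, $\alpha$ commutes with $g$. It then commutes with $\alpha g=\beta^{-1}\alpha\beta$, and hence with $\beta$. This proves the claim.

Now suppose that $a$ violates the lemma. By Lemma~\ref{lem:density} and \eqref{eq:abelian}, some $h\in\Gamma_{R/4n}(y)$ does not commute with $a$. Both $a$ and $hah^{-1}$ lie in $Z$, which contradicts \eqref{eq:csa}.
\end{proof}

\subsection{Step 1:} An abelian subgroup that nearly fixes many directions of a sheet has many short conjugates. Comparing parts (a) and (c) of Proposition~\ref{prop:trace} turns this into a lower bound for the complexity.

\begin{theorem}\label{thm:step1}
Let $\Sigma=(y,E,R)$ be a dense sheet. Then $\cx(\Sigma)\ge L^2$. Moreover, there is an absolute constant $C_2$ such that
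\begin{equation}\label{eq:control}
\log\pk(y',E,r';\varepsilon^2)\le C_2\,\cx(\Sigma)
\end{equation}
whenever $y'\in y+E$ and $r'\ge Re^{-L^3/2}$ satisfy \eqref{eq:plate} for some $r_0\le R/P^2$.
\end{theorem}

\begin{proof}
Let $m=\dim E$, and let $K(\varrho)$ be the maximum of $|A\cap\Gamma_\varrho(y)|$ over abelian subgroups $A$. By Lemma~\ref{lem:density}, $\Gamma_{R/P^2}(y)$ has a non-trivial element. Its powers give $K(R/P)\ge P$. Since $\log K\le Cn^2$, one of the radii $r=Rn^{-1100j}$, $1\le j\le30L$, satisfies
\begin{equation}\label{eq:window}
\log K(6r)\le1.1\log K_1,\qquad\text{where }K_1:=K(n^{-100}r)\ge P.
\end{equation}
By \eqref{eq:plate}, $(y,E,r)$ is a plate. Put $y=0$, $s=n^{-3}r$ and $\delta=1/n$. Proposition~\ref{prop:trace}(a) and Lemma~\ref{lem:contract} give
\begin{equation}\label{eq:upper}
\log\tau(s)\le\cx(\Sigma)+C.
\end{equation}

\noindent 1) Let $A$ be maximal abelian, and let $B\subset A\cap\Gamma_{n^{-100}r}(y)$ with $|B|\ge n^2$. Apply Lemma~\ref{lem:diag} to the Hermitian real and imaginary parts of the operators $u(b)$. We obtain an orthonormal basis $w_1,\dots,w_m$ of $E\otimes\mathbb C$ in which each $u(b)$ is within $n^{-500}$ of a diagonal matrix with entries $\lambda_i(b)$ of modulus $1$. Let $b,b'$ be independent uniform elements of $B$. Call the index $i$ \textit{pinned} if $\Ex|\lambda_i(b)-\lambda_i(b')|^2\le\delta^2$. We claim that if $f$ indices are pinned, then
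\begin{equation}\label{eq:class}
\cx(\Sigma)\ge\log|B|-\log K(6r)+f(L-1)-C.
\end{equation}

Put $a=b^{-1}b'$. For $v\in E$,
\[
|av-v|^2\le|(\rho(b')-\rho(b))v|^2+\delta^2|v|^2+s^2.
\]
In Proposition~\ref{prop:trace}(c), insert the factor $e^{-\delta^2|v|^2/2s^2}\le1$. The integral can then be extended to all of $E$, at the cost of a discarded tail. So the term of $a$ is at least
\[
c\prod_i\big(3\delta^2+|\lambda_i(b)-\lambda_i(b')|^2\big)^{-1/2}.
\]
Define $z\in(0,1)$ by $(1-z)^2=3\delta^2z$. Then $3\delta^2+|\lambda-\lambda'|^2=z^{-1}|1-z\lambda\bar\lambda'|^2$ on the unit circle, and so
\[
\Ex\log\big(3\delta^2+|\lambda_i(b)-\lambda_i(b')|^2\big)=\log\frac1z-2\sum_{k\ge1}\frac{z^k}k\big|\Ex\,\lambda_i(b)^k\big|^2\le2\delta.
\]
Now condition on $b\ne b'$. As $|B|\ge n^2$, the expectation becomes at most $3\delta$. For a pinned index it is at most $\log(5\delta^2)$, by concavity. No value of $a$ has conditional probability above $1/(|B|-1)$. By Jensen's inequality, the sum in Proposition~\ref{prop:trace}(c) is therefore at least $c|B|e^{f(L-1)}$. With \eqref{eq:upper}, this proves \eqref{eq:class}.

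\smallskip
\noindent 2) Choose $A$ so that $B_0=A\cap\Gamma_{n^{-100}r}(y)$ has $K_1$ elements, and diagonalize $B_0$ as above. Lemma~\ref{lem:notranslation} and the pigeonhole principle in the $m$-torus give $\log K_1\le Cm$.

The matrix $(|\langle\bar w_i,w_l\rangle|^2)$ is doubly stochastic. By Birkhoff's theorem, there is a permutation $\pi$ with $|\langle\bar w_i,w_{\pi(i)}\rangle|\ge1/m$ for all $i$. As $u(b)$ is real, $|\lambda_{\pi(i)}(b)-\bar\lambda_i(b)|\le n^{-400}$. The cycles of $\pi$ contain at least $m/3$ disjoint sets of the form $\{i,\pi(i)\}$. Select $j=\lfloor\log K_1/(3L)\rfloor$ of them, say $j_1$ singletons and $j_2$ pairs.

For a singleton, $\lambda_i(b)$ is within $n^{-399}$ of $\pm1$, and we sort $B_0$ by this sign. For a pair, we sort $B_0$ by which of $13n$ equal arcs contains $\lambda_i(b)$. The largest class $B$ has at least $K_12^{-j_1}(13n)^{-j_2}\ge K_1^{1/2}$ elements, and has at least $j_1+2j_2$ pinned indices. By \eqref{eq:window} and \eqref{eq:class},
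\begin{equation}\label{eq:Kbound}
\cx(\Sigma)\ge j(L-5)-0.1\log K_1-C\ge\tfrac15\log K_1\ge L^2.
\end{equation}

\noindent 3) Consider the plate $(y',E,r')$, with packing numbers $\pk'$ and trace $\tau'$. Put $\alpha=\varepsilon^2$, $s_1=n^{-7}\alpha^3r'$ and $s_2=n^7\alpha r'$. By Lemma~\ref{lem:density}, $\Theta_{s_1}\ge4$ on the $n^3r'$-ball of this plate. From \eqref{eq:square} and parts (b), (d) and (a) of Proposition~\ref{prop:trace},
\[
\pk'(\alpha)^2\le\pk'(\alpha^3)\le C\tau'(s_1)\le Cn^{94f}\tau'(s_2)\le Cn^{94f}\pk'(\alpha).
\]
Here $f$ belongs to some $\gamma\ne1$ in $\Gamma_{3n^3r'}(y')$. Thus $\log\pk'(\alpha)\le94fL+C$.

The set $B=\{\gamma,\gamma^2,\dots,\gamma^{n^2}\}$ has $n^2$ elements and lies in $\Gamma_{n^{-100}r}(y)$. On an $f$-dimensional subspace of $E$, each $u(b)$ is within $n^{-8}$ of the identity. Applying the min-max principle to $\Ex\,(u(b)-u(b'))^*(u(b)-u(b'))$, we see that at least $f$ indices are pinned. Now \eqref{eq:class}, \eqref{eq:window} and \eqref{eq:Kbound} give $fL\le C\cx(\Sigma)$, and \eqref{eq:control} follows.
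\end{proof}

\subsection{Step 2:} We build sheets at $k$ successive scales along a given sheet. Their packings multiply, so by Step 1 one of them must be small.

\begin{theorem}\label{thm:step2}
For every dense sheet $\Sigma=(y,E,R)$ there is a sheet $\Sigma'=(y',E',R')$ such that
\[
\cx(\Sigma')\le\tfrac12\cx(\Sigma),\qquad\dim E'\le\dim E,\qquad N(y',R'/30)\ge P^{-Cm_0}N(y,R/30),
\]
and such that $|y'-y|\le R/P$ and $P^{-C}R\le R'\le R/P$. The constant $C$ does not depend on $C_3$.
\end{theorem}

\begin{proof}
Fix an integer $k\ge2C_2$, and put $r_0=RP^{-4k}$. Elements of $\Gamma_{10r_0}(y)$ map the $10r_0$-ball of $y+E$ to within
\[
e_0:=200r_0^2/R=200r_0P^{-4k}
\]
of $y+E$. We construct sheets $\Sigma_1,\dots,\Sigma_k$, points $z_i\in y+E$ within $r_0/2$ of $y$, and radii $r_i\ge r_0P^{-3i}$. We also construct sets $\mathcal P_i$ in the $r_i$-ball about $z_i$ in $y+E$, such that
\begin{equation}\label{eq:induction}
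\mathcal P_i\text{ is }10^{-i}\varepsilon r_i\text{-separated},\qquad\log|\mathcal P_i|=\cx(\Sigma_1)+\dots+\cx(\Sigma_i).
\end{equation}
Start with $z_0=y$ and $\mathcal P_0=\{y\}$. Note that $e_0\le200r_i/P$ throughout.

Given $z_i$, $r_i$ and $\mathcal P_i$, put $\sigma=r_i/P$ and apply \eqref{eq:balance} on $z_i+E$. The component of $\Ex\,t_\gamma$ normal to $E$ is at most $e_0/\sigma\le\theta/2$, so the resulting point $b$ is balanced. Let $\Sigma_{i+1}=(y_{i+1},E_{i+1},R_{i+1})$ be the sheet of Lemma~\ref{lem:ridge}. By that lemma,
\begin{equation}\label{eq:inside}
\dist(y_{i+1},y+E)\le3e_0,\qquad\|(1-\Pi_E)\Pi_{E_{i+1}}\|\le\varepsilon^2.
\end{equation}
In particular $\dim E_{i+1}\le\dim E$.

For $p\in\mathcal P_i$, let $b+\xi_p$ be a translate of $p$ nearest to $b$. Then $|\xi_p|\le2r_i$ and $\dist(\xi_p,E)\le e_0$. By \eqref{eq:horizontal}, applied to $\xi_p/\sigma$, and by Lemma~\ref{lem:ridge}, these vectors are almost orthogonal to the new sheet:
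\begin{equation}\label{eq:orth}
|\Pi_{E_{i+1}}\xi_p|\le\varepsilon^2r_i.
\end{equation}
Put $\varrho=R_{i+1}/P$ and $\lambda=\varrho/2r_i$. Let $\mathcal Q\subset E_{i+1}$ be such that $y_{i+1}+\mathcal Q$ is a packing realizing $\cx(\Sigma_{i+1})$. We claim that the points
\[
y_{i+1}+q+\lambda\xi_p,\qquad(q,p)\in\mathcal Q\times\mathcal P_i,
\]
are $\zeta$-separated, where $\zeta=0.4\cdot10^{-i}\varepsilon\varrho$.

Suppose that $\gamma$ maps the point $(q,p)$ to within $\zeta$ of the point $(q',p')$. Then $t=\gamma y_{i+1}-y_{i+1}$ has length at most $5\varrho$. By the sheet inequalities, $t$ lies within $25\varrho/P$ of $E_{i+1}$, and $\rho(\gamma)$ commutes with $\Pi_{E_{i+1}}$ up to $5/P$. Take components along $E_{i+1}$ and its complement, and use \eqref{eq:orth}:
\[
|t+\rho(\gamma)q-q'|\le\zeta+C\varepsilon^2\varrho,\qquad\lambda|\rho(\gamma)\xi_p-\xi_{p'}|\le\zeta+C\varepsilon^2\varrho.
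\]
The first inequality forces $q=q'$. Since $|\gamma b-b|\le\sigma$, the second gives
\[
\bar d(p,p')\le0.8\cdot10^{-i}\varepsilon r_i+C\varepsilon^2r_i.
\]
So $p=p'$ by \eqref{eq:induction}, and the claim holds.

Project these points, and $y_{i+1}$, to $y+E$. This defines $\mathcal P_{i+1}$ and $z_{i+1}$. By \eqref{eq:inside}, the points move by at most $C\varepsilon^2\varrho$. Hence \eqref{eq:induction} holds for $i+1$, with $r_{i+1}=3\varrho\ge r_iP^{-3}$.

The pair $(z_k,r_k)$ satisfies the hypotheses of Theorem~\ref{thm:step1}, and $10^{-k}\varepsilon\ge\varepsilon^2$. Therefore
\[
\cx(\Sigma_1)+\dots+\cx(\Sigma_k)\le C_2\,\cx(\Sigma).
\]
Let $\Sigma'$ be the $\Sigma_i$ of least complexity. The bound for $N(y',R'/30)$ follows from Lemma~\ref{lem:density} and \eqref{eq:inside}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Start with the sheet of Proposition~\ref{prop:first}, and apply Theorem~\ref{thm:step2} $\lceil2L\rceil$ times. The total loss in $\log N(y,R/30)$ is at most $Cm_0L^3=4CG/C_3$. Fix $C_3$ so that this is at most $0.1G$. Then all the sheets are dense. All scales used are at least $e^{-CL^3}\ge\Lambda^{-1}$. Each sheet is obtained directly from Lemma~\ref{lem:ridge}, so the omitted errors do not accumulate.

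The last sheet has complexity at most $2^{-2L}CnL<1$. This contradicts Theorem~\ref{thm:step1}.
\end{proof}

\appendix
\section{Facts on Short Isometries and Almost Commuting Matrices}

\subsection{Short Isometries}

Let $X$ and $\Gamma$ be as in Theorem~\ref{thm:main}, and use normal coordinates at $x$. If $d(x,\gamma x)$ is small, the \textbf{translational part} of $\gamma$ is $t(\gamma)=\exp_x^{-1}(\gamma x)$. Its \textbf{rotational part} $\rho(\gamma)\in O(T_xX)$ is $d\gamma_x$ followed by parallel transport back to $x$. The affine map $v\mapsto t(\gamma)+\rho(\gamma)v$ is exactly inverse to that of $\gamma^{-1}$.

We use the standard comparison estimates of \cite[Chapters~2 and~6]{BK}. If $|t(\gamma)|$, $|t(\gamma')|$, $|v|$ and $|w|$ are at most a small absolute constant, then, with $\gamma(v)$ denoting the true action,
\begin{equation}\label{eq:BK}
\begin{gathered}
|\gamma(v)-t(\gamma)-\rho(\gamma)v|\le C|t(\gamma)|\,|v|\,(|t(\gamma)|+|v|),\\
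\|\rho(\gamma\gamma')-\rho(\gamma)\rho(\gamma')\|\le C|t(\gamma)|\,|t(\gamma')|,\\
d(v,w)=|v-w|\big(1+O(|v|^2+|w|^2)\big).
\end{gathered}
\end{equation}
The norms are operator norms, and the constants do not depend on $n$.

\begin{lemma}\label{lem:zass}
There is an absolute $c_0>0$ such that $\mu(x)\le c_0$ implies $N(x,c_0)\le e^{Cn^2}$. Consequently $\mu\ge e^{-Cn^2}$ everywhere.
\end{lemma}

\begin{proof}
Put $\|g\|=|t(g)|+\|\rho(g)-1\|$, and let $g\ne1$ minimize it. Some $h\in\Gamma_{c_0}(x)$ does not commute with $g$; put $g'=hgh^{-1}$. If $\|g\|$ is small, \eqref{eq:BK} gives $\|g'\|\le C\|g\|$, and the commutator of $g$ and $g'$ has norm at most $C\|g\|\,\|g'\|<\|g\|$. This commutator is then trivial, contrary to \eqref{eq:csa}. So $\|g\|\ge c$.

If $c_0$ is small compared with $c$, the rotational parts of distinct elements of $\Gamma_{c_0}(x)$ are at least $c/2$ apart. The unit ball of an $n^2$-dimensional normed space contains at most $e^{Cn^2}$ such points. The last claim follows by counting the powers of a non-trivial element of $\Gamma_{\mu(x)}(x)$.
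\end{proof}

\subsection{Almost Commuting Matrices}

For two matrices, a sharper form of the next lemma is due to Pearcy and Shields \cite{PS}. We write $\|\cdot\|_2$ for the Hilbert--Schmidt norm.

\begin{lemma}\label{lem:diag}
Let $\mathcal F$ be a family of Hermitian $m\times m$ matrices with $\|[Y,Z]\|_2\le\beta$ for all $Y,Z\in\mathcal F$. Then, in some orthonormal basis, every member of $\mathcal F$ is within $5m^{3/2}\beta^{1/2}$ of a diagonal matrix in operator norm.
\end{lemma}

\begin{proof}
We may assume $\beta>0$. Put $g=4\sqrt{m\beta}$. We refine an orthogonal decomposition step by step, each time replacing the matrices by their block-diagonal parts. All commutators will stay at most $2\beta$.

Suppose that, on some block, a member has a gap of length at least $g$ between consecutive eigenvalues. Split the block at this gap. Taking the commutator with that member shows that the new off-diagonal blocks of every member have Hilbert--Schmidt norm at most $2\beta/g$. Deleting them increases the norm of a commutator by at most $4(2\beta/g)^2=\beta/m$.

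The process stops after fewer than $m$ steps. By then each member has changed by at most $2m\beta/g$ in operator norm, and is within $mg$ of a scalar on each block.
\end{proof}

\end{document}
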